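\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\bd}{\partial}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PML}{\mathcal{PML}}

\begin{document}

\begin{abstract}
Boileau and Zieschang found 3-manifolds whose Heegaard genus is $3/2$ times the rank of the fundamental group, and Li found hyperbolic 3-manifolds whose genus exceeds the rank. We construct, for every $\epsilon>0$, closed hyperbolic 3-manifolds whose genus is more than $2-\epsilon$ times the rank. The gap comes from the cyclic order of a family of essential annuli around a solid torus, which constrains Heegaard surfaces but does not affect the group. It also follows that homotopy equivalent compact hyperbolizable 3-manifolds can have Heegaard genera in a ratio greater than $2-\epsilon$.
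\end{abstract}

\title{Annuli, rank and Heegaard genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $M$ be a closed, orientable 3-manifold, with Heegaard genus $g(M)$ and with fundamental group of rank $r(M)$. Then $r(M)\le g(M)$, and Waldhausen asked whether the two are equal. In \cite{BZ}, Boileau and Zieschang found Seifert fibered spaces of rank 2 and genus 3. Schultens and Weidmann \cite{SW} found graph manifolds for which $g-r$ is arbitrarily large, and Li \cite{L1} did the same for hyperbolic manifolds.

Two questions lie behind this paper.

The first is how large $g/r$ can be. Li's large differences come from repeating one example, which does not improve the ratio. We know of no earlier example, hyperbolic or not, with a ratio above $3/2$. Ab\'ert and Nikolov \cite{AN} showed that the ratio would be unbounded if hyperbolic 3-manifold groups had fixed price. In the other direction, Biringer and Souto \cite{BiS} bound the genus in terms of the rank and the injectivity radius, and Zevenbergen \cite{Z} shows that $g=r$ for all but finitely many closed arithmetic manifolds of each rank.

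The second concerns the way a Heegaard surface crosses an essential torus or annulus. Thompson \cite{T} gave conditions under which, in a toroidal manifold, some essential surface meets a minimal genus Heegaard surface in at most four curves. When there are many curves, a single handle can do work on both sides, and the genus can be much smaller than the sum of the genera of the two sides; see \cite{LQ}. The same saving can be made among the generators of the group. One may ask whether a saving which is available to the group is always available to a Heegaard surface. We show that almost all of it can be lost.

\begin{Thm}\label{Main}
For every $\epsilon>0$ there is a closed, orientable, hyperbolic 3-manifold $M$ with
$$g(M)>(2-\epsilon)\,r(M).$$
\end{Thm}

\begin{Thm}\label{Homotopy}
For every $\epsilon>0$ there are compact, orientable, irreducible, atoroidal 3-manifolds $N$ and $N'$, with incompressible boundary, such that $N$ is homotopy equivalent to $N'$ and $g(N)>(2-\epsilon)\,g(N')$.
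\end{Thm}

We do not decide whether $g/r$ is bounded, and all our examples are Haken.

Here is the idea. We build a block with two annuli in its boundary. It takes about $2m$ handles to cross the block, but only about $m$ if the two annuli are joined. We stack up many blocks and attach all the annuli to one solid torus $D\times S^1$. As far as the group is concerned, every block now has its annuli joined. Complicated gluing maps force a Heegaard splitting to cross the blocks one at a time, so different blocks must use disjoint parts of the disk $D$. If the pairs of annuli are linked in $\bd D$, only one block can make the saving.

The generators we use are modeled on those of Weidmann \cite{W} and Li \cite{L1}, in which one element first supplies a conjugate of a known element and later supplies a second generator. Reordering annuli around a solid torus is a familiar source of homotopy equivalences \cite{J,AC}.

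\subsection{Outline of the paper}

Section 2 collects what we need about distance and thin position. Theorem \ref{Main} is proved in Section 3 and Theorem \ref{Homotopy} in Section 4.

\section{Background and Definitions}

All surfaces and 3-manifolds are orientable, and all gluing maps reverse orientation. Closed incompressible surfaces have no sphere components.

\subsection{Meridians and distance}

Let $P$ be a compact connected surface of genus at least two. A simple closed curve in $P$ is {\it trivial} if it bounds a disk, {\it peripheral} if it is parallel into $\bd P$, and {\it essential} otherwise. The {\it distance} between two sets of essential curves is measured in the curve complex of $P$. If $P$ lies in the boundary of a 3-manifold $C$, a {\it meridian} is an essential curve in $P$ which bounds a disk in $C$.

We use the following argument of Kobayashi and Luo; see \cite{He}. Let $\DD$ and $\DD'$ be sets of essential curves, neither of which is dense in the space $\PML(P)$ of projective measured laminations. Pairs of fixed points of pseudo-Anosov maps are dense, so there is a pseudo-Anosov map $\psi$ whose attracting point $\lambda$ is not in the closure of $\DD$ and whose repelling point is not in the closure of $\DD'$. Then
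\begin{equation}\label{far}
d(\DD,\psi^s\DD')\to\infty \quad\text{as } s\to\infty.
\end{equation}
For otherwise there are paths of a fixed length from $\psi^s\DD'$ to $\DD$ for infinitely many $s$. Their first vertices converge to $\lambda$. Since $\lambda$ is filling and uniquely ergodic, so do their second vertices, and so on, which puts $\lambda$ in the closure of $\DD$.

\subsection{Thin position and generalized Heegaard splittings}

We follow \cite{ST,SSS}. A {\it generalized Heegaard splitting} of a compact 3-manifold cuts it along connected closed incompressible surfaces, the {\it thin surfaces}, into connected pieces $Z_1,\dots,Z_k$. Each $Z_i$ has a Heegaard surface $H_i$ of positive genus, which divides $\bd Z_i$ into $\bd_-Z_i$ and $\bd_+Z_i$. Each thin surface lies in $\bd_+Z_i\cap\bd_-Z_{i'}$ for some $i<i'$. The splitting is {\it strongly irreducible} if every $H_i$ is. Put
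$$h_\pm(Z_i)=\tfrac12\bigl(\chi(\bd_\pm Z_i)-\chi(H_i)\bigr)\ge 0,\qquad \nu(Z_i)=\tfrac12\bigl(h_-(Z_i)+h_+(Z_i)\bigr).$$
If $W$ is a union of pieces, define $h_\pm(W)$ and $\nu(W)$ by summing over the pieces. Let $\bd_\pm W$ consist of the components of $\bd W$ which lie in $\bd_\pm Z_i$ for some $Z_i\subset W$.

A minimal genus Heegaard splitting of a closed irreducible $M\ne S^3$ can be untelescoped to a strongly irreducible generalized Heegaard splitting with $\nu(M)=g(M)-1$.

\begin{Lem}\label{count}
Let $W$ be a union of pieces of a generalized Heegaard splitting.
\begin{enumerate}
\item $4\nu(W)\ge|\chi(\bd_-W)-\chi(\bd_+W)|$.
\item Suppose $W$ is connected and $\bd_\pm W\neq\emptyset$. If $\mathcal L$ is a local system of $d$-dimensional vector spaces on $W$, then
$$d\cdot h_\pm(W)\ge\dim H^1(W,\bd_\pm W;\mathcal L).$$
\end{enumerate}
\end{Lem}

\begin{proof}[Proof of Lemma \ref{count}]
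The non-negative numbers $h_-(W)$ and $h_+(W)$ differ by $\frac12(\chi(\bd_-W)-\chi(\bd_+W))$, which gives (1). The splitting builds $W$ from $\bd_\pm W$ with $c_i$ handles of index $i$, where $c_1-c_0=h_\pm(W)$. Since $H^0(W,\bd_\pm W;\mathcal L)=0$, the first cohomology has dimension at most $d(c_1-c_0)$.
\end{proof}

A complicated gluing map forces a thin surface. We use the following form of this principle, due to Bachman \cite{B}; for a separating surface see also Li \cite{L2}. A bound on $\nu$ is the same as a bound on the genus of the amalgamated splitting.

\begin{Thm}[\cite{B}]\label{barrier}
Let $Z$ be a compact irreducible 3-manifold with incompressible boundary, possibly disconnected, no component of which is an $I$-bundle. Fix two components of $\bd Z$ of the same genus, at least two, and fix a number $\nu_0$. The two components can be glued, giving a surface $F$ in a manifold $Z'$, so that:
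\begin{enumerate}
\item every incompressible torus in $Z'$ can be isotoped off $F$;
\item $F$ is isotopic to a thin surface of every strongly irreducible generalized Heegaard splitting of $Z'$ with $\nu\le\nu_0$.
\end{enumerate}
\end{Thm}

\section{Proof of Theorem 1}

Fix integers $R\ge4$ and $m\ge 6$, and put
$$\gamma=2mR+R+1.$$
Let $F$ be a closed surface of genus $\gamma$, let $A$ be an annulus, and let $\Phi$ be a torus with two holes.

We first construct the block, and establish its cohomology and the position of its incompressible surfaces. We then attach $R$ blocks to a solid torus, and estimate the rank from above and the genus from below.

\begin{Def}\label{halves}
For $Q=A$ or $\Phi$, the {\it marked surface} of $Q\times[0,1]$ is $(Q\times0)\cup(\bd Q\times[0,1])$. It is homeomorphic to $Q$.

To form $C_-$, start with $F\times[0,1]$, and mark $m+1$ disjoint annuli $d_0,\dots,d_m$ in $F\times1$ whose complement is connected. By boundary connected sum, attach $m+1$ copies of $A\times[0,1]$, with marked surfaces $a_0,\dots,a_m$, and three solid tori.

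To form $C_+$, start with $F\times[0,1]$, and mark $m$ disjoint annuli $d_1',\dots,d_m'$ in $F\times 1$ whose complement is connected. Attach $m$ copies of $A\times[0,1]$, with marked surfaces $a_1',\dots,a_m'$, and two copies of $\Phi\times[0,1]$, with marked surfaces $\Phi^a$ and $\Phi^d$.

In both cases the summands are attached to $F\times1$, along {\it summing disks} which miss all marked surfaces. Write $F_\pm$ for $F\times0\subset C_\pm$, and $P_\pm$ for the closure of the unmarked part of $\bd C_\pm-F_\pm$.
\end{Def}

Each of $P_-$ and $P_+$ is connected, of genus $\gamma-m+2$, with $4m+4$ boundary components. Every component of $\bd P_\pm$ is non-zero in $H_1(C_\pm)$. Let $\DD_\pm$ be the set of meridians of $C_\pm$ in $P_\pm$.

\begin{Def}\label{block}
A {\it block} is a manifold $B=C_-\cup_\phi C_+$, where the homeomorphism $\phi:P_+\to P_-$ joins the marked surfaces end to end in the two cyclic orders
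$$a_0,a_1',a_1,\dots,a_m',a_m,\Phi^a \qquad\text{and}\qquad d_0,d_1',d_1,\dots,d_m',d_m,\Phi^d.$$
These form two surfaces of genus two, $A^a\cup\Phi^a$ and $A^d\cup\Phi^d$, where $A^a$ and $A^d$ are annuli. Let $G$ be the union of the two surfaces, so that $\bd B=F_-\cup F_+\cup G$. Let $P\subset B$ be the image of $P_\pm$.

The group $\pi_1(C_-)$ is the free product of $\pi_1(F_-)$ with a free group on the cores of the $a_i$ and of the three solid tori. A {\it coloring} is a homomorphism from $\pi_1(C_-)$ to the symmetric group $S_3$ which sends the core of each $a_i$ to a transposition and kills $\pi_1(F_-)$ and the solid tori. The block is {\it good} if:
\begin{enumerate}
\item every coloring kills the boundary of the summing disk of each $a_i'$;
\item $d(\DD_-,\phi\DD_+)>2R\gamma+4$.
\end{enumerate}
\end{Def}

\begin{Lem}\label{exist}
There is a good block.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{exist}]
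We first arrange (1). The connected sum of $m$ trefoils has an $(m+1)$-bridge presentation, and it has $3^{m+1}$ Fox 3-colorings. So every assignment of transpositions to the upper bridges extends over the knot group. Slide the $m+1$ summands $A\times[0,1]$ of $C_-$ together, and identify their sum with the exterior of the upper bridges, so that $a_0,\dots,a_m$ occur in order along the knot. For $1\le i\le m$, a neighborhood of the shadow of the lower bridge from $a_{i-1}$ to $a_i$ is a pair of pants in $P_-$. These pairs of pants are disjoint, and the third boundary curve of each is killed by every coloring. By the classification of surfaces, there is a gluing map $\phi_0$ which defines a block and takes the pair of pants cut off by the summing disk of $a_i'$ to the $i$th of these. It satisfies (1).

Next we show that $\DD_\pm$ is not dense in $\PML(P_\pm)$. Let $E$ be the summing disk of one summand $A\times[0,1]$. The curve $\bd E$ cuts $P_\pm$ into a pair of pants and a surface $P''$ of genus $h=\gamma-m+2$. On each side we will choose a maximal system of disjoint, non-parallel, essential arcs with ends on $\bd E$, so that each arc, closed up in $E$, is non-zero in $H_1(C_\pm)$.

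In the pair of pants there is one such arc, and it has this property. For $P''$, take a $4h$-gon with opposite sides identified, and triangulate it by the diagonals from one corner. Every edge is non-zero in the homology of this closed surface. Replace one edge by several parallel copies, put one hole in each resulting bigon, and surround each hole by a loop at the vertex. Removing a disk about the vertex gives a maximal arc system in $P''$. The loops about the holes are non-zero in $H_1(C_\pm)$. Each other arc has a class $v+w$, where $w$ is a sum of boundary classes and $v$ is a non-zero class in a fixed subsurface of genus $h$ with one boundary component. Choose this subsurface to contain a handle of $F\times 1$, so that its homology maps non-trivially to $H_1(C_\pm;\mathbb Q)$. Homeomorphisms of the subsurface fix each $w$ and act on the classes $v$ through $Sp(2h,\mathbb Z)$. This group is Zariski dense in $Sp(2h,\mathbb R)$, so one of them makes all the classes $v+w$ non-zero in $H_1(C_\pm)$.

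The measured laminations which cross $\bd E$ and give positive weight to every chosen arc form a non-empty open set. It contains no meridian. For if a disk meets $E$ minimally and non-trivially, an outermost subdisk gives an arc of its boundary which closes up in $E$ to a null-homotopic loop.

Now choose $\psi$ as in (\ref{far}) for $\DD_-$ and $\phi_0\DD_+$. The elements of $\pi_1(P_-)$ killed by all colorings form a normal subgroup of finite index. Some power of $\psi$ preserves this subgroup and each component of $\bd P_-$. If $s$ is a large multiple of that power, then $\phi=\psi^s\phi_0$ gives a good block.
\end{proof}

From now on $B$ is a fixed good block. Let $\sigma:\pi_1(C_-)\to\{\pm1\}$ be the sign of a coloring, which does not depend on the coloring. It is trivial on the boundaries of the summing disks of $C_+$ and on the components of $\bd d_i'$, so it extends over $B$. Fix an extension $\sigma$. It is $-1$ on the core of $A^a$ and $+1$ on the core of $A^d$. Let $k$ be the field with three elements, and let $k_\sigma$ be the local system given by $\sigma$.

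\begin{Lem}\label{cohom}
$\dim H^1(B,F_\pm\cup G;k_\sigma)\ge 2m-9$, for either sign.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{cohom}]
All coefficients are in $k_\sigma$. There is an exact sequence
$$0\to H^1(C_+,P)\to H^1(B,F_-)\to H^1(C_-,F_-)\to H^2(C_+,P).$$
The manifold $C_+$ deformation retracts to the union of $P$, its $m+2$ summing disks, and the $m$ annuli $d_i'$. The coefficients are trivial on these annuli. So $H^1(C_+,P)$ has dimension $m$, and $H^2(C_+,P)$ has one coordinate for each disk and each annulus.

Since $S_3=k\rtimes\{\pm1\}$, the colorings form a subspace of $H^1(C_-,F_-)$ of dimension $m+1$. A coloring kills both components of $\bd d_i'$, because they are freely homotopic in $C_-$ into $F_-$. It also kills the boundaries of $m$ of the summing disks. So its image in $H^2(C_+,P)$ vanishes in all but two fixed coordinates, and
$$\dim H^1(B,F_-)\ge m+(m+1)-2=2m-1.$$
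As $\dim H^1(G)\le 8$, we get $\dim H^1(B,F_-\cup G)\ge 2m-9$.

The pair $(B,F_-)$ has Euler characteristic $\chi(G)/2=-2$, and has no homology in degrees 0 and 3. By duality,
$$\dim H^1(B,F_+\cup G)=\dim H_2(B,F_-)\ge 2m-3.\qedhere$$
\end{proof}

The next lemma is the usual argument that an incompressible surface bounds the distance \cite{Ha,BS,L3}. We include it because $P$ has boundary.

\begin{Lem}\label{sweep}
The block $B$ is irreducible, and $F_\pm$, $\Phi^a$ and $\Phi^d$ are incompressible in it. Let $\Sigma\subset B$ be an incompressible surface whose boundary, if any, consists of cores of $a_0$ and $d_0$. If $|\chi(\Sigma)|\le2R\gamma$, then $\Sigma$ can be isotoped rel boundary so that every curve of $\Sigma\cap P$ is peripheral in $P$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{sweep}]
To begin with, let $\Sigma$ be any properly imbedded surface with $\bd\Sigma$ disjoint from $P$. In each of $C_\pm$, shrink a neighborhood of one summing disk to a thin tube transverse to $\Sigma$. This gives a product $P\times[0,1]$, disjoint from $\bd\Sigma$, with levels $P_t$ isotopic to $P$, as follows. Call a regular level $P_t$ {\it low} if $\Sigma\cap P_t$ misses a meridian of $C_-$, and {\it high} if it misses a meridian of $C_+$. Then $P_0$ is low and $P_1$ is high. We may assume that $t$ is a Morse function on $\Sigma$ with distinct critical values. The curves just below a critical value and those just above it can be made disjoint in $P$.

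Suppose a curve of $\Sigma\cap P_t$ bounds a disk in $\Sigma$ and is non-trivial in $P_t$. An innermost such curve bounds a disk on one side of $P_t$. It is not peripheral, so it is a meridian, and $P_t$ is low or high.

\smallskip
Case 1: $\Sigma$ is an essential sphere, or a compressing disk for $F_\pm$, $\Phi^a$ or $\Phi^d$.

If every regular level contains a non-trivial curve, then every one is low or high, and the distance is at most 3. So some level has only trivial curves. Surgery along them produces an essential sphere or a compressing disk of the same kind in $C_-$ or $C_+$. There is none, and this proves the first assertion.

\smallskip
Case 2: $\Sigma$ is as in the second assertion.

Curves which are trivial in a level bound disks in $\Sigma$, and can be removed by an isotopy which moves only those disks. Suppose the conclusion fails. Then every regular level contains an essential curve. Consider the levels after the last low one and before the next high one. If there are none, the distance is at most 3. In this range a curve is trivial in $P_t$ exactly when it is trivial in $\Sigma$. Call a saddle {\it essential} if all three of its curves are non-trivial. There are at most $|\chi(\Sigma)|$ essential saddles.

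Let $[s,s']$ be an interval in this range with regular endpoints and no essential saddle. After the trivial curves in $P_s$ and $P_{s'}$ are removed, $\Sigma$ meets $P\times[s,s']$ in incompressible annuli. Those with both ends on $P_s$ can be pushed across $P_s$. Since the conclusion fails, some annulus joins an essential curve of $P_s$ to $P_{s'}$. Thus one essential curve persists from each essential saddle to the next. These curves, together with an essential curve and a meridian at each end of the range, give a path from $\DD_-$ to $\phi\DD_+$ of length at most $|\chi(\Sigma)|+4$. This contradicts the choice of $B$.
\end{proof}

\begin{Def}\label{book}
Let $B_1,\dots,B_R$ be copies of $B$, and let $V=D\times S^1$ be a solid torus. Choose $2R$ disjoint arcs in $\bd D$. The {\it book} $Y$ is obtained by gluing the annuli
$$A^a_1,\dots,A^a_R,\ A^d_1,\dots,A^d_R,$$
in this counterclockwise order, to the annuli of $\bd V$ over these arcs. We glue so that, in the counterclockwise direction, $A^a_j$ runs from $a_m$ to $a_0$ and $A^d_j$ runs from $d_0$ to $d_m$. The boundary of $Y$ consists of $2R$ copies of $F$ and one surface of genus $2R+1$.

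Remove a collar $G\times[0,1]$ from each $B_j$, and call what remains $B_j^0$. Let $U$ be the union of $V$ and these collars. The collars of the annuli enlarge $V$ to a solid torus $D^+\times S^1$. The rest of $U$ consists of $2R$ {\it pages} $\Phi\times[0,1]$, each attached to $D^+\times S^1$ along $\bd\Phi\times[0,1]$. A closed surface in $U$ is {\it standard} if it is a union of levels of pages and annuli of the form (arc in $D^+$)$\,\times\, S^1$.
\end{Def}

\begin{Lem}\label{rank}
The group $\pi_1(B_j\cup V)$ is generated by $\pi_1(F_-)$ and $m+4$ further elements.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{rank}]
Choose a base point in $F_-$. Join it to each $d_i$ by an arc in $F\times[0,1]\subset C_-$, and to each $a_i$ by an arc through the summing disk of $a_i$. Orient the cores of these annuli in parallel with the core of $V$, and write $d_i$ and $a_i$ for the resulting group elements. Note that $d_i\in\pi_1(F_-)$.

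Use the base arcs to close up the following paths: $\alpha_i$ runs across $A^a$ from $a_0$ to $a_i$; $\delta_i$ runs across $A^d$ from $d_0$ to $d_i$; and $\tau$ runs across $V$ from $d_0$ to $a_0$. Then $\alpha_0=\delta_0=1$ and
$$a_i=\alpha_i^{-1}a_0\alpha_i,\qquad d_i=\delta_i^{-1}d_0\delta_i,\qquad a_0=\tau^{-1}d_0\tau.$$
A spanning arc of any $a_i'$ is homotopic rel endpoints into $P$, so each $\alpha_i$ is in the image of $\pi_1(C_-)$. The retraction of $C_+$ used in Lemma \ref{cohom} shows that $\pi_1(B_j\cup V)$ is generated by $\pi_1(C_-)$, the $\delta_i$, and $\tau$.

Let $\Gamma$ be the subgroup generated by $\pi_1(F_-)$, the cores of the three solid tori, and
$$x_i=\delta_i^{-1}\tau\alpha_i,\qquad 0\le i\le m.$$
Since $x_i^{-1}d_ix_i=a_i$, the group $\Gamma$ contains the image of $\pi_1(C_-)$. So it contains each $\alpha_i$. It also contains $\tau=x_0$, and hence $\delta_i=\tau\alpha_ix_i^{-1}$. Therefore $\Gamma$ is the whole group.
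\end{proof}

\begin{Lem}\label{standard}
The book $Y$ is irreducible and has incompressible boundary. Let $\Sigma\subset Y$ be a closed incompressible surface with $|\chi(\Sigma)|\le 2R\gamma$, each component of which has genus less than $\gamma$. Then $\Sigma$ is isotopic to a standard surface in $U$. In particular, $Y$ contains no incompressible torus.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{standard}]
By Lemma \ref{sweep} the $2R$ gluing annuli are incompressible, so $Y$ is irreducible. A compressing disk for $\bd Y$ must meet these annuli. If it meets them minimally, an outermost subdisk is a boundary compressing disk for one of them. That subdisk cannot lie in $V$, where the two ends of an annulus lie in different components of $V\cap\bd Y$. If it lies in a block, two copies of it banded along the annulus compress $\Phi^a$ or $\Phi^d$. So $\bd Y$ is incompressible.

Isotop $\Sigma$ to meet the gluing annuli in cores of the copies of $a_0$ and $d_0$. Apply Lemma \ref{sweep} in each block. Then $\Sigma$ misses a surface $P'$ obtained from $P$ by removing a collar of $\bd P$. By an innermost circle argument we may assume that it also misses all the summing disks, and hence the three solid tori.

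In the summand $F\times[0,1]$ of $C_\pm$, let $F'$ be the complement in $F$ of a neighborhood of the marked annuli, chosen so that $F'\times 1$ lies in the union of $P'$ and the summing disks. Then $F'$ is connected, $\chi(F')=2-2\gamma$, and $\Sigma$ misses $F'\times\{0,1\}$. After trivial circles on $\bd F'\times[0,1]$ are removed, each component of $\Sigma\cap(F'\times[0,1])$ is a level copy of $F'$ or an annulus parallel into $\bd F'\times[0,1]$. A level copy would give a component of $\Sigma$ of genus at least $\gamma$. So $\Sigma$ can be pushed off $F'\times[0,1]$.

The union of $F_\pm$, $P'$, the summing disks, the solid tori and the two products $F'\times[0,1]$ is now disjoint from $\Sigma$. The complement in the block of a neighborhood of this union is a collar of $G$. So we may assume $\Sigma\subset U$.

Finally, make $\Sigma$ meet the annuli between the pages and $D^+\times S^1$ minimally. Its components in the pages are then levels, and those in $D^+\times S^1$ are vertical annuli. A torus contains no copy of $\Phi$ with non-trivial boundary, so an incompressible torus would lie in $D^+\times S^1$, which is impossible.
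\end{proof}

\begin{Lem}\label{genus}
Form $X$ from $Y$ by gluing $F_+\subset B_j$ to $F_-\subset B_{j+1}$ for $1\le j<R$, by any homeomorphisms. Call the resulting surfaces $F_1,\dots,F_{R-1}$. If these are thin surfaces of a generalized Heegaard splitting of $X$, then
$$\nu(X)\ge(R-3)(2m-11).$$
\end{Lem}

\begin{proof}[Proof of Lemma \ref{genus}]
Suppose $F_j$ lies in $\bd_+Z_i$. Put $X_j=Z_1\cup\dots\cup Z_i$, let $X_j'$ be the union of the other pieces, and let $L_j=X_j\cap X_j'$. Thus $L_j$ is a union of thin surfaces and contains $F_j$. Of any two of the $X_j$, one contains the other.

\smallskip
Case 1: $|\chi(L_j-F_j)|\ge2\gamma-2$ for some $j$.

Both $\bd_+X_j$ and $\bd_-X_j'$ contain $L_j$, while $\bd_-X_j$ and $\bd_+X_j'$ are disjoint parts of $\bd X$. Applying Lemma \ref{count}(1) to $X_j$ and $X_j'$ gives
$$4\nu(X)\ge 2|\chi(L_j)|-|\chi(\bd X)|\ge 4(2\gamma-2)-\bigl(2(2\gamma-2)+4R\bigr)=8mR,$$
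which is more than we need.

\smallskip
Case 2: $|\chi(L_j-F_j)|<2\gamma-2$ for every $j$.

Lemma \ref{standard} applies to $\Sigma=\bigcup_j(L_j-F_j)$, so we may assume that $\Sigma$ is a standard surface in $U$. Then $L_j$ meets $B_1^0\cup\dots\cup B_R^0$ only in $F_j$. Hence $B_1^0,\dots,B_j^0$ lie in one of $X_j$ and $X_j'$, and $B_{j+1}^0,\dots,B_R^0$ lie in the other.

For $2\le j\le R-1$, cut $X$ along all the $L_i$ and let $W_j$ be the component containing $B_j^0$. It is a union of pieces, and it contains no other $B_i^0$. The block $B_j^0$ lies in exactly one of $X_{j-1}$ and $X_j$. For otherwise one of these two sets would contain $B_{j-1}^0$ but not $B_{j+1}^0$, and the other would contain $B_{j+1}^0$ but not $B_{j-1}^0$, although they are nested. It follows that one of $F_{j-1}$ and $F_j$ is in $\bd_-W_j$ and the other is in $\bd_+W_j$.

The arcs of $\Sigma$ cut $D^+$ into disks. Let $\Delta_j^a$ and $\Delta_j^d$ be the disks which lie next to $B_j^0$, along its copies of $A^a$ and $A^d$ respectively. Their products with $S^1$ lie in $W_j$. Suppose that $\Delta_j^a=\Delta_j^d$ for two values of $j$. Then $D^+$ contains two disjoint arcs, each joining the positions of $A^a_j$ and $A^d_j$ for one of these values. This is impossible, because any two such pairs are linked in $\bd D^+$. So
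$$\Delta_j^a\ne\Delta_j^d$$
for at least $R-3$ values of $j$ between $2$ and $R-1$. Fix such a $j$. It is enough to show that $\nu(W_j)\ge2m-11$.

Regard $\{\pm1\}$ as the center of the quaternion group $Q_8$. We claim that $\sigma$ extends to a homomorphism $\pi_1(W_j)\to Q_8$. The manifold $W_j$ is made of $B_j^0$, solid tori $\Delta\times S^1$, and slabs $\Phi\times[s,s']$ cut from pages. The two slabs adjacent to $B_j^0$ are collars, and we count them as part of $B_j^0$ for the moment. Then the parts meet along annuli parallel to the $S^1$ factor. The block meets only $\Delta_j^a\times S^1$ and $\Delta_j^d\times S^1$, each in one annulus. Send the core of $\Delta_j^a\times S^1$ to $-1$, and the cores of all the other solid tori to $+1$. This agrees with $\sigma$, since $\Delta_j^a\neq\Delta_j^d$. On each remaining slab we need a homomorphism from $\pi_1(\Phi)$ with prescribed values in $\{\pm1\}$ on the two boundary curves. One exists because $\Phi$ has genus one and both $1$ and $-1$ are commutators in $Q_8$. The values on the annuli are central, so van Kampen's theorem combines these homomorphisms. This proves the claim.

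The inclusion $Q_8\subset SL_2(k)$ now gives a local system $\mathcal L$ of dimension two on $W_j$, which restricts to $k_\sigma\oplus k_\sigma$ on $B_j^0$. Let $U_j=W_j\cap U$. Every component of $U_j$ meets $B_j^0$ in a component of its copy of $G$, so $U_j$ has at most two components. Let $F_*$ be whichever of $F_{j-1}$ and $F_j$ lies in $\bd_-W_j$. Then $\bd_-W_j\subset F_*\cup U_j$, and with coefficients in $\mathcal L$ there is an exact sequence
$$H^0(F_*\cup U_j,\bd_-W_j)\to H^1(W_j,F_*\cup U_j)\to H^1(W_j,\bd_-W_j).$$
The first term has dimension at most 4. By excision and Lemma \ref{cohom}, the second has dimension at least $2(2m-9)$. Lemma \ref{count}(2) gives $h_-(W_j)\ge2m-11$. The same argument applies to $h_+(W_j)$, so $\nu(W_j)\ge 2m-11$.
\end{proof}

\smallskip
\noindent{\em Conclusion of proof of Theorem \ref{Main}:}

For each $h\ge2$ fix a compact hyperbolic 3-manifold $K_h$ with connected totally geodesic boundary of genus $h$; see for example \cite{PZ}. Let $\kappa_h$ be its Heegaard genus. Since the boundary is connected, $\pi_1(K_h)$ is generated by $\kappa_h$ elements.

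Take $n$ copies of $Y$ and list their $nR$ blocks, book by book. Glue the surface $F_+$ of each block to the surface $F_-$ of the next, and call the result $N$. It is a chain of $n$ manifolds $X$ as in Lemma \ref{genus}. Close it up with two copies of $K_\gamma$ and $n$ copies of $K_{2R+1}$ to get $M$. We make all these gluings one at a time, choosing each map by Theorem \ref{barrier} with $\nu_0=2nRm$. By Lemma \ref{standard}, the hypotheses of that theorem hold at each step.

The manifold $M$ is irreducible and Haken. Undoing the gluings in reverse order, we can isotop any incompressible torus into a copy of $Y$ or of some $K_h$. There is no such torus, so $M$ is hyperbolic by Thurston's theorem \cite{Th}.

We claim that
\begin{equation}\label{lower}
g(M)\ge n(R-3)(2m-11).
\end{equation}
We may assume $g(M)\le\nu_0$. Untelescope a minimal genus splitting of $M$. By Theorem \ref{barrier}, the last gluing surface is a thin surface, after an isotopy. Cutting along it leaves a strongly irreducible generalized Heegaard splitting with the same $\nu$, so we can repeat the argument. Thus every gluing surface is a thin surface. Since $\nu$ is additive and non-negative, (\ref{lower}) follows from Lemma \ref{genus}.

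To bound the rank, start with the first copy of $K_\gamma$ and add the sets $B_j\cup V$ in order. Each meets the union of its predecessors in $F_-$, or in the disjoint union of $F_-$ and $V$. By Lemma \ref{rank} each requires at most $m+5$ new generators. Adding the remaining copies of the $K_h$ gives
\begin{equation}\label{upper}
r(M)\le nR(m+5)+n\kappa_{2R+1}+2\kappa_\gamma.
\end{equation}
As $n\to\infty$, the ratio of the bounds (\ref{lower}) and (\ref{upper}) tends to
$$\frac{(R-3)(2m-11)}{R(m+5)+\kappa_{2R+1}}.$$
As $m\to\infty$ this tends to $2(R-3)/R$. So $g(M)>(2-\epsilon)r(M)$ if we choose $R$, then $m$, then $n$ large enough. \qed

\section{Proof of Theorem 2}

Let $N\subset M$ be as above. Define $N'$ in the same way, with the same gluing maps, but rotate the arcs in each $\bd D$ to new positions so that the annuli occur in the order
$$A_1^a,A_1^d,\ A_2^a,A_2^d,\ \dots,\ A_R^a,A_R^d.$$
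Retracting each $V$ to its core gives the same space in both cases, so $N$ and $N'$ are homotopy equivalent. The first paragraph of the proof of Lemma \ref{standard} does not use the order of the annuli, so both are irreducible with incompressible boundary. Their common fundamental group is a subgroup of $\pi_1(M)$, so both are atoroidal.

Amalgamating splittings of $N$ and of the $K_h$ gives a splitting of $M$. By (\ref{lower}),
$$g(N)\ge n(R-3)(2m-11)-n\kappa_{2R+1}-2\kappa_\gamma.$$

Let $B^*$ be obtained from $B$ by gluing $A^a$ to $A^d$, matching $a_i$ with $d_i$ and $a_i'$ with $d_i'$. In $C_-$, each summand $A\times[0,1]$ becomes a collar on an annulus of $F\times1$, and its summing disk becomes the cocore of a 1-handle. So $C_-$ becomes $F\times[0,1]$ with $m+4$ one-handles attached. In the same way $C_+$, together with a collar of the closed surface $\Phi^a\cup\Phi^d$, becomes a compression body with negative boundary $F_+\cup\Phi^a\cup\Phi^d$. Thus $B^*$ is built from $F_-$ with $m+4$ one-handles and some 2-handles.

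In $N'$ the annuli $A_j^a$ and $A_j^d$ are adjacent, and they run in opposite directions around $\bd D$. An arc of $D$ cuts them off from the others, and the part of $V$ beyond this arc turns $B_j$ into a copy of $B^*$. So $N'$ is obtained from a chain of $nR$ copies of $B^*$ by attaching $n$ solid tori, each along $R$ longitudinal annuli in the surfaces $\Phi^a\cup\Phi^d$. Attaching such a solid torus amounts to adding $R-1$ one-handles and $R-1$ two-handles. Therefore
$$g(N')\le\gamma+nR(m+5).$$
Choosing $R$, $m$ and $n$ large, in that order, gives $g(N)>(2-\epsilon)g(N')$. \qed

\end{document}
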